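\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{cons}[thm]{Construction}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Rr}{\mathbb{R}}

\begin{document}

\title[Limit cycles of Abel equations]{A superpolynomial lower bound for the limit cycles of Abel equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{34C07, 34C25, 37C27}
\keywords{Smale--Pugh problem, Abel equation, limit cycles, critical periods}

\begin{abstract}
For every $c>0$ and all large $n$ we find an Abel equation $x'=A(t)x^3+B(t)x^2$, with trigonometric or polynomial coefficients of degree at most $n$, that has at least $n^c$ hyperbolic limit cycles. Thus the Smale--Pugh problem admits no polynomial bound. We deduce that the number of critical periods of a planar polynomial center also outgrows every power of the degree.
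\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Smale--Pugh problem asks how many limit cycles an Abel equation
\begin{equation}\label{eq:abel}
\frac{dx}{dt}=A(t)\,x^3+B(t)\,x^2
\end{equation}
can have when $A$ and $B$ are trigonometric polynomials of given degree. A parallel version has polynomial coefficients on an interval. For the background we refer to \cite{Ily02,Gas24}. Write $\mathcal A_{\rm trig}(n)$ and $\mathcal A_{\rm pol}(n)$ for the suprema of the number of limit cycles in the two versions, when $\deg A,\deg B\le n$ (see Definition~\ref{defn:cycle}). We show that neither is bounded by a polynomial in $n$.

\begin{thm}\label{thm:main}
Let $c>0$. For every sufficiently large $n$ there exist a trigonometric and a polynomial Abel equation \eqref{eq:abel} of degree at most $n$, each with at least $n^c$ hyperbolic limit cycles. In particular
\[
\lim_{n\to\infty}\frac{\log\mathcal A_{\rm trig}(n)}{\log n}=\lim_{n\to\infty}\frac{\log\mathcal A_{\rm pol}(n)}{\log n}=\infty .
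\]
\end{thm}

\begin{cor}\label{cor:monic}
For every $d\ge4$, Theorem~\ref{thm:main} also holds for the monic equations $x'=x^d+A(t)x^3+B(t)x^2$.
\end{cor}

The range of $d$ is optimal, since monic equations of degree $d\le3$ in $x$ have at most $d$ limit cycles \cite{LN80}.

Our second result concerns the period function of a center. Its isolated critical points are called \emph{critical periods}, and their number is a classical companion of the number of limit cycles \cite{CJ89,Gas21}.

\begin{thm}\label{thm:periods}
Let $c>0$. For every sufficiently large $D$ there exists a planar polynomial vector field of degree at most $D$ with a nondegenerate center whose period annulus carries at least $D^c$ critical periods.
\end{thm}

\emph{Previous lower bounds.} Lins Neto \cite{LN80} showed that the number of limit cycles of \eqref{eq:abel} is unbounded when the degree is unrestricted. His count is linear in the degree. Further linear bounds are due to \'Alvarez, Gasull and Yu \cite{AGY08}. Huang, Torregrosa and Villadelprat \cite{HTV20} obtained $2(n+m)-1$ cycles for trigonometric coefficients of degrees $n$ and $m$, so $\mathcal A_{\rm trig}(n)\ge4n-1$. See \cite{LH26} for a recent account. We know of no published superlinear bound. Ilyashenko's upper bound for monic equations \cite{Ily00} involves the size of the coefficients. For critical periods, the published lower bounds known to us are quadratic in $D$ \cite{GLY10,Cen21,DMT25}.

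For general planar fields of degree $D$, Liu, Qin and Sun \cite{LQS26} constructed $\Omega(D^{2.221004})$ limit cycles, and Lundberg \cite{Lun26} constructed $\Omega(D^4)$. Such bounds do not pass to \eqref{eq:abel}, which is cubic in the unknown and has only two free coefficients. The implication runs in the opposite direction (Remark~\ref{rem:rigid}).

\emph{Idea of the proof.} We use the amplification scheme of \cite{LQS26}. There, one counts fixed points of compositions of power maps, called words. Let $V$ be the first variation of a family of words. Conjugating a rapidly varying power flow by a member of the family produces $e^{aV}$, for any $a$, times a positive weight. From such terms one assembles $\psi\circ V$ for a fixed template $\psi$. Each sign change of $V$ then splits into many, while the length is multiplied by a constant, and the step is repeated. Finally a polycycle, called the host, realizes the resulting word as a rescaled return map.

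We add three things. First, commutators let us multiply variations, in the spirit of Ben-Or and Cleve \cite{BC92}. The template may therefore be any sum of products of exponential sums, at a cost polynomial in the size of that expression. This allows us to replace the numerical template of \cite{LQS26} by a counterexample to Koiran's real $\tau$-conjecture \cite{NP26}, which makes the exponent arbitrarily large. Second, we construct a host inside the class \eqref{eq:abel}. After the classical substitution $y=1/x$, two explicit solutions cross on the line $y=0$ and form a polycycle with arbitrary prescribed saddle ratios. Third, we read the displacement function of an Abel equation off the period function of a reversible center.

The failure of the real $\tau$-conjecture (Theorem~\ref{thm:tau}) is quoted from the recent preprint \cite{NP26} and is not reproved. It is the only nonclassical result that we quote, and it enters only through Lemma~\ref{lem:exponent}. We obtain no explicit superpolynomial rate and no upper bound.

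\emph{Structure.} In Section~\ref{sec:frame} we derive the results above from three theorems and a proposition. The compiler is treated in Section~\ref{sec:compiler}, the host in Sections~\ref{sec:hostA} and~\ref{sec:hostB}, and the period function in Section~\ref{sec:periods}.

\section{The reduction to three theorems}\label{sec:frame}

\subsection{Abel equations and alternations}

\begin{defn}\label{defn:cycle}
Equation \eqref{eq:abel} is \emph{trigonometric} if $A,B$ are real trigonometric polynomials and the time interval is $[0,2\pi]$. It is \emph{polynomial} if $A,B$ are real polynomials and the time interval is $[-1,1]$. Its \emph{degree} is $\max(\deg A,\deg B)$. The \emph{Poincar\'e map} $\Pi$ sends the initial value of a solution to its final value. It is analytic and increasing on an open interval containing $0$. A \emph{limit cycle} is an isolated fixed point of $\Pi$, and it is \emph{hyperbolic} if $\Pi'\ne1$ there.
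\end{defn}

\begin{defn}\label{defn:alt}
A real function $f$ \emph{has $M$ alternations} on a set if that set contains points $z_0<\dots<z_M$ with $f(z_{i-1})f(z_i)<0$ for $1\le i\le M$. An Abel equation has $M$ alternations if $\Pi-\id$ has $M$ alternations on the positive part of its domain.
\end{defn}

\begin{lem}\label{lem:sard}
If \eqref{eq:abel} has $M$ alternations, then for some constant $b$ the equation with $B+b$ in place of $B$ has at least $M$ positive hyperbolic limit cycles.
\end{lem}

\begin{proof}
Let $0<x_0<\dots<x_M$ be the points of alternation. The function $\delta(x,b):=\Pi_b(x)-x$ is analytic near $[x_0,x_M]\times\{0\}$. By the variational equation, $\partial_b\delta$ is the integral of $x(t)^2$ against a positive weight, so $\partial_b\delta>0$. Hence $\{\delta=0\}$ is a smooth curve. The critical points of its projection to the $b$-axis are the points where $\partial_x\delta=0$. By Sard's theorem there is a regular value $b$ so small that the signs of $\delta(x_i,b)$ are unchanged. Each interval $(x_{i-1},x_i)$ then contains a simple zero.
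\end{proof}

\subsection{Words and families}

\begin{defn}\label{defn:word}
A \emph{word with $S$ segments} is a composition $W=g_S\circ\dots\circ g_1$, where $g_k(x)=a_k+x^{\nu_k}$, $a_k\in\Rr$, $\nu_k>0$, and $\nu_1\cdots\nu_S=1$. Its \emph{domain} consists of the points $x$ at which every $g_k$ receives a positive argument.
\end{defn}

Put $I:=[-1,1]$. For $\mu>0$ the flow of the vector field $e^{-\mu z}\partial_z$ is
\[
E_{\mu,\eta}(z):=\mu^{-1}\log(e^{\mu z}+\mu\eta),
\]
defined where the argument of the logarithm is positive. Its inverse is $E_{\mu,-\eta}$.

\begin{defn}\label{defn:family}
A \emph{family of length $n\ge1$} is an expression
\[
W_\eta=E_{\mu_n,\alpha_n+\beta_n\eta}\circ\dots\circ E_{\mu_1,\alpha_1+\beta_1\eta}\qquad(\mu_i>0,\ \alpha_i,\beta_i\in\Rr)
\]
such that $W_0$ is defined and equal to the identity on a neighbourhood of $I$. Then $W_\eta(z)$ is analytic in $(\eta,z)$ near $\{0\}\times I$. The \emph{variation} of the family is $V:=\partial_\eta W_\eta|_{\eta=0}$. We denote by $\mathcal F(n,M)$ the set of families of length at most $n$ whose variation has $M$ alternations on $I$.
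\end{defn}

\begin{lem}\label{lem:terminal}
If $\mathcal F(n,M)\neq\emptyset$, there is a word $W$ with an even number $S\le2n$ of segments such that $W-\id$ has $M$ alternations on the domain of $W$.
\end{lem}

\begin{proof}
Take a family in $\mathcal F(n,M)$. Since $(W_\eta-\id)/\eta\to V$, the function $W_\eta-\id$ has $M$ alternations on $I$ for small $\eta>0$. In the coordinate $x=e^z$, the map $E_{\mu,\alpha}$ is $x\mapsto\mu\alpha+x^\mu$ followed by $x\mapsto x^{1/\mu}$. The change of coordinate is increasing, so it preserves the signs of the displacement.
\end{proof}

\subsection{The three main ingredients}

A \emph{template of type $(k,r,\ell)$} is a function
\begin{equation}\label{eq:template}
\psi(u)=\sum_{i=1}^k\prod_{j=1}^r\sum_{l=1}^{\ell}c_{ijl}\,e^{a_{ijl}u}\qquad(a_{ijl},c_{ijl}\in\Rr).
\end{equation}

Koiran's real $\tau$-conjecture \cite{Koi11} asserted a bound, polynomial in $kr\ell$, on the number of real roots of a nonzero sum of $k$ products of $r$ polynomials with at most $\ell$ monomials each. Hrube\v s \cite{Hru20} showed that it implies the $\tau$-conjecture for Newton polygons, which is refuted in \cite{NP26}. We use the resulting statement.

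\begin{thm}[{\cite[Theorem~1.1 and Section~5.1]{NP26}}]\label{thm:tau}
The real $\tau$-conjecture is false. That is, for every $c>0$ there exist $k,r,\ell\ge1$ and polynomials $f_{ij}\in\Rr[X]$, each with at most $\ell$ monomials, such that $F=\sum_{i=1}^k\prod_{j=1}^rf_{ij}$ is nonzero and has more than $(2kr\ell)^c$ distinct real roots.
\end{thm}

\begin{thm}\label{thm:compiler}
Suppose that a template of type $(k,r,\ell)$ has $R$ alternations on $\Rr$. If $\mathcal F(n,M)$ is nonempty, then so is $\mathcal F(12kr^2\ell\,n,\,RM)$.
\end{thm}

\begin{thm}\label{thm:host}
Let $W$ be a word with an even number $S\ge2$ of segments, and suppose that $W-\id$ has $M$ alternations on the domain of $W$. Then there exist a trigonometric and a polynomial Abel equation of degree at most $10S$, each with $M$ alternations.
\end{thm}

Theorem~\ref{thm:periods} needs one more step.

\begin{prop}\label{prop:center}
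Suppose that a trigonometric Abel equation of degree at most $n$ has $M$ alternations. Then some planar polynomial vector field of degree at most $4n+16$ has a nondegenerate center with at least $M-1$ critical periods in its period annulus.
\end{prop}

\subsection{Iteration and arithmetic}

\begin{prop}\label{prop:iteration}
Suppose that a template of type $(k,r,\ell)$ has $R\ge2$ alternations. Put $L:=12kr^2\ell$ and $\beta:=\log R/\log L$. For every $n\ge40$ there exist a trigonometric and a polynomial Abel equation of degree at most $n$ with at least $R^{-1}(n/40)^\beta$ alternations.
\end{prop}

\begin{proof}
The family $E_{1,\eta}\circ E_{2,-\eta}$ has variation $e^{-z}-e^{-2z}$, so it lies in $\mathcal F(2,1)$. By Theorem~\ref{thm:compiler} and induction, $\mathcal F(2L^j,R^j)\ne\emptyset$ for all $j\ge0$. Lemma~\ref{lem:terminal} and Theorem~\ref{thm:host} give equations of degree at most $40L^j$ with $R^j$ alternations. Choose $j$ with $L^j\le n/40<L^{j+1}$. Then $R^{j+1}=(L^{j+1})^\beta>(n/40)^\beta$.
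\end{proof}

\begin{lem}\label{lem:exponent}
The exponent $\beta$ in Proposition~\ref{prop:iteration} can be made arbitrarily large.
\end{lem}

\begin{proof}
Let $c\ge3$, take $F$ from Theorem~\ref{thm:tau}, and put $m:=kr\ell$. Then $F$ has $Z>(2m)^c\ge8$ distinct real roots. After replacing $F(X)$ by $F(-X)$ if necessary, it has $Z_+\ge(Z-1)/2$ distinct positive roots. They cut $(0,\infty)$ into $Z_++1$ intervals. After replacing $F$ by $-F$ if necessary, $F$ is positive on at least half of them.

Choose a point in each of these intervals, and a root between any two consecutive chosen points. This gives at least $Z_+$ points, along which $F-\delta$ alternates in sign for small $\delta>0$. So $\psi(u):=F(e^u)-\delta$ is a template of type $(k+1,r,\ell)$ with $R:=Z_+-1$ alternations, and
\[
R\ge(Z-3)/2\ge Z/4\ge(2m)^{c-2}.
\]
For this template $L=12(k+1)r^2\ell\le24m^2\le(2m)^5$. Hence $\beta\ge(c-2)/5$.
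\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:periods}]
Fix a template with $\beta>c$. Then $R^{-1}(n/40)^\beta\ge n^c$ for large $n$, and Theorem~\ref{thm:main} follows from Proposition~\ref{prop:iteration} and Lemma~\ref{lem:sard}. For Theorem~\ref{thm:periods}, apply Propositions~\ref{prop:iteration} and~\ref{prop:center} with $n=\lfloor(D-16)/4\rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monic}]
Finitely many hyperbolic limit cycles persist when we add $\delta x^d$ to \eqref{eq:abel}, with $\delta>0$ small. Rescaling $x$ by a constant then makes the leading coefficient equal to $1$.
\end{proof}

\begin{rem}\label{rem:rigid}
For trigonometric $A,B$ of degree at most $n$, the system
\[
\dot\theta=1,\qquad\dot\rho=\tfrac1n\,\rho\,\big(A(2\theta)\rho^{4n}+B(2\theta)\rho^{2n}\big)
\]
in polar coordinates is a planar polynomial field of degree at most $4n+1$. It becomes \eqref{eq:abel} for $x=\rho^{2n}$ and $t=2\theta$. So the cycles of Theorem~\ref{thm:main} also occur in planar fields with constant angular speed.
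\end{rem}

\section{The compiler: exponentials, sums, products}\label{sec:compiler}

\subsection{Operations on families}

Let $W$ and $U$ be families of lengths $n$ and $n'$, with variations $w$ and $u$. Reversing the list of flows in $W_\eta$ and negating the times gives a family $W_\eta^{-1}$ of length $n$ with variation $-w$. Replacing $\eta$ by $\lambda\eta$ multiplies the variation by $\lambda$. The family $U_\eta\circ W_\eta$ has variation $u+w$. Finally, for fixed small $\xi$,
\begin{equation}\label{eq:conj}
\eta\mapsto U_\xi^{-1}\circ W_\eta\circ U_\xi\quad\text{is a family of length }n+2n'\text{ with variation }\frac{w\circ U_\xi}{U_\xi'} .
\end{equation}

\begin{defn}\label{defn:class}
Let $\mathcal V(n)$ be the set of $f\in C^\infty(I)$ with the following property. For every integer $q\ge0$, every $\delta>0$ and every sufficiently large real $\mu$, there is a family of length at most $n$ whose variation $V$ satisfies
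\[
\|e^{\mu z}V-f\|_{C^q(I)}<\delta .
\]
\end{defn}

Part (1) of the next lemma is the mechanism of \cite[Lemma~4.5]{LQS26}.

\begin{lem}\label{lem:calculus}
\begin{enumerate}
\item If $V$ is the variation of a family of length at most $n$, then $c\,e^{aV}\in\mathcal V(2n+1)$ for all $a,c\in\Rr$.
\item If $f\in\mathcal V(n)$ and $g\in\mathcal V(n')$, then $f+g\in\mathcal V(n+n')$.
\item If $f\in\mathcal V(n)$ and $g\in\mathcal V(n')$, then $fg\in\mathcal V(2n+2n')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $U$ be the family with variation $V$, and put $\xi:=-a/\mu$. For large $\mu$, the family $\eta\mapsto U_\xi^{-1}\circ E_{\mu,c\eta}\circ U_\xi$ has length at most $2n+1$. By \eqref{eq:conj} its variation is
\[
c\,e^{-\mu U_\xi(z)}/U_\xi'(z).
\]
Taylor's formula in $\xi$ gives $-\mu(U_\xi(z)-z)=aV(z)+O(1/\mu)$ and $U_\xi'=1+O(1/\mu)$ in every $C^q(I)$. So $e^{\mu z}$ times the variation tends to $ce^{aV}$ in $C^q(I)$.

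(2) Compose the two families that belong to the same $\mu$.

(3) Fix $q$ and $\delta'\in(0,1)$. For large $\mu$ there are families $U$ and $W$, of lengths at most $n$ and $n'$, with variations
\[
u=e^{-\mu z/3}\tilde f,\qquad w=e^{-2\mu z/3}\tilde g,
\]
where $\tilde f,\tilde g$ are within $\delta'$ of $f,g$ in $C^{q+1}(I)$. For fixed small $\xi\ne0$ consider
\[
\eta\mapsto U_\xi^{-1}\circ W_\eta\circ U_\xi\circ W_\eta^{-1}.
\]
This family has length at most $2n+2n'$. By \eqref{eq:conj} its variation is
\[
\frac{w\circ U_\xi}{U_\xi'}-w=\xi\,(uw'-u'w)+O(\xi^2)\quad\text{in }C^q(I),
\]
with a constant depending on $\mu$ and on the two families. Moreover
\[
uw'-u'w=e^{-\mu z}\Big(-\frac\mu3\tilde f\tilde g+\tilde f\tilde g'-\tilde f'\tilde g\Big).
\]
Rescale $\eta$ by $-3/(\mu\xi)$. The new variation $V$ satisfies
\[
e^{\mu z}V=\tilde f\tilde g-\frac3\mu\big(\tilde f\tilde g'-\tilde f'\tilde g\big)+O(\xi)\quad\text{in }C^q(I).
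\]
The expression in parentheses is bounded in $C^q(I)$ independently of $\mu$. So the right-hand side is within any given $\delta$ of $fg$ if $\delta'$ is small, $\mu$ is large, and then $\xi$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:compiler}}

Let $V$ be the variation of a family in $\mathcal F(n,M)$, alternating at $z_0<\dots<z_M$. Let the template $\psi$ alternate at $u_0<\dots<u_R$. Choose $\Lambda>0$ with $|\Lambda V(z_i)|>\max_j|u_j|$ for all $i$. On each interval $(z_{i-1},z_i)$ the function $\Lambda V$ takes the values $u_0,\dots,u_R$ at a monotone sequence of points, by the intermediate value theorem. Hence $f:=\psi\circ(\Lambda V)$ has $R$ alternations on each of these $M$ intervals, and so $RM$ alternations on $I$.

By Lemma~\ref{lem:calculus}(1) and (2), every inner sum of \eqref{eq:template}, evaluated at $u=\Lambda V$, lies in $\mathcal V(\ell(2n+1))$. So does the constant $1$. Let $2^h$ be the least power of $2$ that is at least $r$. Pad each product to $2^h$ factors and multiply along a balanced binary tree. By Lemma~\ref{lem:calculus}(3), each level multiplies the length by $4$, and $4^h\le4r^2$. Adding the $k$ products gives
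\[
f\in\mathcal V\big(4kr^2\ell(2n+1)\big)\subset\mathcal V(12kr^2\ell\,n).
\]
Apply Definition~\ref{defn:class} with $q=0$ and with $\delta$ smaller than $|f|$ at all $RM+1$ points of alternation. The variation of the resulting family has the sign of $f$ at these points. \qed

\section{The host I: polycycle, perturbations, full rank}\label{sec:hostA}

For $y>0$, the substitution $x=1/y$ turns
\begin{equation}\label{eq:second}
y\,\frac{dy}{dt}=P(t)+Q(t)\,y
\end{equation}
into \eqref{eq:abel} with $A=-P$ and $B=-Q$. The positive solutions of \eqref{eq:second} are the orbits in $\{y>0\}$ of the vector field
\begin{equation}\label{eq:field}
\dot t=y,\qquad\dot y=P(t)+Q(t)\,y .
\end{equation}
We fix a word as in Theorem~\ref{thm:host}, with segments $g_k(x)=a_k+x^{\nu_k}$, and treat both kinds of coefficients together.

\subsection{The polycycle}

\begin{setup}\label{setup:host}
In the trigonometric case, $t$ runs over $\Rr/2\pi\mathbb Z$, and
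\[
s(t):=\sin\frac{St}2,\qquad t_k:=\frac{2\pi k}S,\qquad h_k(t):=\Big(\frac{\sin(S(t-t_k)/2)}{S\sin((t-t_k)/2)}\Big)^2\qquad(1\le k\le S).
\]
Let $\mathcal Z$ be the space of trigonometric polynomials of degree at most $S/2$.

In the polynomial case, $t$ runs over $[-1,1]$ with the ends identified. Let $s$ be the Chebyshev polynomial of degree $S$, let $t_1<\dots<t_S$ be its zeros, and put
\[
h_k(t):=(1-t\,t_k)\Big(\frac{s(t)}{S(t-t_k)}\Big)^2 .
\]
Let $\mathcal Z$ be the space of polynomials of degree at most $S$.

Indices are taken modulo $S$. Let $J_k$ be the open arc from $t_k$ to $t_{k+1}$, and let $m_k$ be its midpoint. In the polynomial case $m_0=m_S$ is the identified end.
\end{setup}

The $h_k$ are the Fej\'er and the Hermite--Fej\'er interpolation bases. In both cases
\[
h_k\ge0,\qquad\sum_kh_k=1,\qquad h_k(t_l)=\delta_{kl},\qquad\deg h_k<2S .
\]
Also $|s|\le1$, the zeros $t_k$ of $s$ are simple, and $s$ has sign $(-1)^k$ on $J_k$. In the polynomial case the coefficients below may jump at $m_0$. This is harmless, because $t=m_0$ serves only as the first and the last section.

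\begin{cons}\label{cons:field}
For small $\tau\in\Rr$ put $\nu_S(\tau):=\nu_S+\tau$, and $\nu_k(\tau):=\nu_k$ for $1\le k<S$. Let
\[
\pi_k:=\frac1{1+\nu_k(\tau)}\ \ (k\text{ even}),\qquad\pi_k:=\frac{\nu_k(\tau)}{1+\nu_k(\tau)}\ \ (k\text{ odd}),\qquad p:=(1-s^2)\sum_k\pi_kh_k+\frac{s^2}2 .
\]
For $\zeta\in\mathcal Z$ define
\[
P:=p(1-p)\,s\,s'+s^2\zeta,\qquad Q:=(2p-1)\,s'+p's .
\]
\end{cons}

Thus $0<p<1$ and $p(t_k)=\pi_k$. Since $\deg p<4S$, the degrees of $P$ and $Q$ are at most $10S$.

\begin{lem}\label{lem:polycycle}
\begin{enumerate}
\item For $\zeta=0$, the function $\varphi$ equal to $sp$ on the even arcs $J_k$ and to $-s(1-p)$ on the odd arcs is a positive solution of \eqref{eq:second} on each arc.
\item For every $\zeta$, the point $(t_k,0)$ is a hyperbolic saddle of \eqref{eq:field}. Its eigenvalues $-\mu_k<0<\lambda_k$ satisfy $\mu_k/\lambda_k=\nu_k(\tau)$, and its eigendirections have slopes $-\mu_k$ and $\lambda_k$.
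\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\zeta=0$ we have
\begin{align*}
P+Q\cdot sp&=sp\,(s'p+sp'),\\
P-Q\cdot s(1-p)&=s(1-p)\big(s'(1-p)-sp'\big).
\end{align*}
So $sp$ and $-s(1-p)$ both solve \eqref{eq:second}. In the polynomial case $\varphi(-1)=\varphi(1)=\frac12$, so the two halves of $J_S$ fit together.

(2) The term $s^2\zeta$ does not affect the linear part at $(t_k,0)$. Its characteristic equation is $\lambda^2-Q(t_k)\lambda-P'(t_k)=0$, with roots $\pi_ks'(t_k)$ and $-(1-\pi_k)s'(t_k)$. The eigenvector of a root $\lambda$ is $(1,\lambda)$. Since $s'(t_k)$ has sign $(-1)^k$, the ratio $\mu_k/\lambda_k$ is $(1-\pi_k)/\pi_k$ for even $k$ and $\pi_k/(1-\pi_k)$ for odd $k$. Both equal $\nu_k(\tau)$.
\end{proof}

\subsection{Separatrix gaps and full rank}

For $\zeta=0$, the graph of $\varphi$ over $J_k$ is both the upper unstable separatrix of $(t_k,0)$ and the upper stable separatrix of $(t_{k+1},0)$. We use the stable manifold theorem with parameters and smooth dependence on initial data \cite[Chapters~V and~IX]{Har02}. For small $(\zeta,\tau)$ they show that these separatrices are graphs over the two halves of $J_k$. The graphs are smooth in $(t,\zeta,\tau)$ up to the saddles, and positive away from them.

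Let $u_k$ and $v_k$ be the heights at $t=m_k$ of the unstable and the stable one, respectively. Put $\Delta_k(\zeta,\tau):=u_k-v_k$, so that $\Delta_k(0,\tau)=0$.

\begin{prop}\label{prop:rank}
There is a continuous map $(d,\tau)\mapsto\zeta(d,\tau)\in\mathcal Z$, defined near the origin of $\Rr^S\times\Rr$, such that $\zeta(0,0)=0$ and $\Delta_k(\zeta(d,\tau),\tau)=d_k$ for all $k$.
\end{prop}

\begin{proof}
By the implicit function theorem it suffices to prove that $D_\zeta\Delta(0,0):\mathcal Z\to\Rr^S$ is onto. In this proof $P$ and $\varphi$ refer to $(\zeta,\tau)=(0,0)$.

Fix $k$ and a direction $\zeta$. The derivative $w(t)$ of either separatrix in this direction is bounded. By \eqref{eq:second} it satisfies
\[
w'=-P\varphi^{-2}w+s^2\zeta/\varphi .
\]
With $G(t):=\exp\int_{m_k}^tP\varphi^{-2}$ this reads $(Gw)'=Gs^2\zeta/\varphi$. At both ends of $J_k$, the functions $P$ and $\varphi$ have simple zeros and $P'>0$. So $P\varphi^{-2}$ has simple poles with positive residues there, and $G\to0$ at both ends. Integrating from each saddle to $m_k$ and subtracting, we get
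\[
D_\zeta\Delta_k(0,0)\,\zeta=\int_{J_k}\frac{Gs^2}{\varphi}\,\zeta\,dt .
\]
The weight $Gs^2/\varphi$ is positive and bounded on $J_k$.

Suppose that $\sum_kc_kD_\zeta\Delta_k(0,0)=0$ with $(c_k)\ne0$. Choose signs $\epsilon_k=\pm1$ with $\epsilon_kc_k=|c_k|$. The set $K:=\{k:\epsilon_{k-1}\ne\epsilon_k\}$ has even cardinality. Hence $\prod_{k\in K}\sin((t-t_k)/2)$ in the trigonometric case, and $\prod_{k\in K}(t-t_k)$ in the polynomial case, belongs to $\mathcal Z$. Up to an overall sign, this function has sign $\epsilon_k$ on every $J_k$. Taking it as $\zeta$ gives $\sum_kc_kD_\zeta\Delta_k(0,0)\zeta>0$, a contradiction.
\end{proof}

\section{The host II: corner passages and calibration}\label{sec:hostB}

\subsection{Corner passages}

We need the leading term of the classical Dulac asymptotics \cite{Mou90}, \cite[Chapter~5]{Rou98}; see also \cite[Lemma~7.1]{LQS26}. Consider a smooth family of planar fields with a hyperbolic saddle with eigenvalues $-\mu<0<\lambda$. Take sections transverse to one stable and one unstable separatrix. Give them smooth coordinates that vanish on these separatrices and are positive in the sector between them. Then the transition map is
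\[
h\mapsto\kappa\,h^{\mu/\lambda}(1+o(1))\qquad(h\to0^+),
\]
where $\kappa$ is positive and continuous in the parameters, and the error is locally uniform in them.

\begin{lem}\label{lem:passage}
There are positive continuous functions $\kappa_k(\zeta,\tau)$, defined near $(0,0)$, with the following property. For small $h>0$, the solution of \eqref{eq:second} with $y(m_{k-1})=v_{k-1}+h$ is positive on $[m_{k-1},m_k]$, and
\[
y(m_k)=v_k+\Delta_k+\kappa_k\,h^{\nu_k(\tau)}(1+o(1))\qquad(h\to0^+),
\]
uniformly for $(\zeta,\tau)$ near $(0,0)$.
\end{lem}

\begin{proof}
The solution cannot blow up, since $dy/dt$ is bounded for $y\ge1$. It stays above the stable separatrix for $t<t_k$. It cannot tend to the saddle, because it does not lie on the stable manifold. So $y(t_k)>0$, and for $t>t_k$ the solution stays above the unstable separatrix. Hence it is positive and passes through the sector between the two upper separatrices. Now apply the Dulac asymptotics, Lemma~\ref{lem:polycycle}(2), and $u_k=v_k+\Delta_k$.
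\end{proof}

\subsection{Proof of Theorem~\ref{thm:host}}

We choose the scales as in \cite[Section~7.2]{LQS26}. Put $\kappa_k^0:=\kappa_k(0,0)$. For small $\sigma>0$ let
\[
\sigma_0=\sigma_S:=\sigma,\qquad\sigma_k:=\kappa_k^0\,\sigma_{k-1}^{\nu_k}\quad(1\le k<S).
\]
All $\sigma_k$ tend to $0$ with $\sigma$. Since $\nu_1\cdots\nu_S=1$, we have $\sigma_{S-1}=C\sigma^{1/\nu_S}$ for a constant $C>0$. Therefore
\[
\tau(\sigma):=\frac{\log(\sigma/\kappa_S^0)}{\log\sigma_{S-1}}-\nu_S\longrightarrow0\qquad(\sigma\to0^+).
\]
With $\tau=\tau(\sigma)$, the identity $\kappa_k^0\sigma_{k-1}^{\nu_k(\tau)}=\sigma_k$ holds for every $k=1,\dots,S$. By Proposition~\ref{prop:rank} there is $\zeta(\sigma)\to0$ with $\Delta_k(\zeta(\sigma),\tau(\sigma))=\sigma_ka_k$ for all $k$.

Take these parameters in Construction~\ref{cons:field}. By Lemma~\ref{lem:passage}, the solution with $y(m_{k-1})=v_{k-1}+\sigma_{k-1}\xi$ satisfies
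\[
\frac{y(m_k)-v_k}{\sigma_k}=a_k+\frac{\kappa_k(\zeta,\tau)}{\kappa_k^0}\,\xi^{\nu_k(\tau)}(1+o(1))\longrightarrow g_k(\xi)\qquad(\sigma\to0^+),
\]
uniformly for $\xi$ in compact subsets of $(0,\infty)$.

Let $\xi$ be in the domain of $W$. By induction on $k$, for small $\sigma$ the solution starting at $y(m_0)=v_0+\sigma\xi$ is positive over one full turn. Since $v_S=v_0$, it ends at
\[
v_0+\sigma\big(W(\xi)+o(1)\big).
\]
Apply this to the $M+1$ points at which $W-\id$ alternates, and fix a small $\sigma$. The displacement of $y$ over one turn then has $M$ alternations. Hence so does the displacement of $x=1/y$, which solves \eqref{eq:abel} with $A=-P$ and $B=-Q$. In the trigonometric case we finally translate time so that $m_0=0$, which does not change the degree. \qed

\section{From Abel equations to critical periods}\label{sec:periods}

We follow the Abel equation forwards along the upper half of a thin annulus and backwards along the lower half. We then slow the motion down near the axis of symmetry, so that the period records only the two end values. Speed factors that nearly vanish on a curve were used in \cite{DMT25}, and thin annuli in \cite{Lun26}.

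\begin{proof}[Proof of Proposition~\ref{prop:center}]
Translate time so that $\Pi$ is the transition from $t=-\pi$ to $t=\pi$. Let $\Pi-\id$ alternate at $0<x_0<\dots<x_M$.

\emph{A rational time.} Put $t=-4\arctan u$, so that $t$ runs from $-\pi$ to $\pi$ as $u$ runs from $1$ to $-1$. Since $e^{it}=(1-iu)^4/(1+u^2)^2$, equation \eqref{eq:abel} becomes
\begin{equation}\label{eq:rational}
\frac{dx}{du}=\frac{a(u)x^3+b(u)x^2}{N(u)},\qquad N(u):=(1+u^2)^{2n+1},
\end{equation}
where $a$ and $b$ are real polynomials of degree at most $4n$.

\emph{The field.} For $\varepsilon,\eta,\kappa>0$ and $(X,Y)\in\Rr^2$ put
\[
w:=\frac{X^2+Y^2-1}\varepsilon,\qquad H:=(\eta^2+Y^2)\big(1+(1+\kappa Xw)^2\big)>0,
\]
and consider the vector field
\[
H\cdot\Big(N(X)\,(-Y,X)-\frac\varepsilon2\,Y\big(a(X)w^3+b(X)w^2\big)\,(X,Y)\Big).
\]
Its degree is at most $8+(4n+8)=4n+16$. Its linear part at the origin is $2\eta^2(-Y,X)$. In polar coordinates $(\rho,\theta)$ we have $\dot\theta=HN(X)>0$ and
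\begin{equation}\label{eq:polar}
\frac{dw}{d\theta}=-Y\rho^2\,\frac{a(X)w^3+b(X)w^2}{N(X)} .
\end{equation}
The right-hand side is odd in $\theta$. So a solution that exists on $[0,\pi]$ extends to an even solution on $[-\pi,\pi]$, and gives a closed orbit.

As $\varepsilon\to0$, equation \eqref{eq:polar} tends to \eqref{eq:rational} with $u=\cos\theta$, uniformly for bounded $w$. Hence, for small $\varepsilon$, the solution with $w(0)=x_M$ exists on $[0,\pi]$. Every solution starting closer to the origin is trapped between it and the solution $\rho=0$, so it also exists on $[0,\pi]$. Thus the origin is a nondegenerate center, and its period annulus contains all orbits with $w(0)\in[x_0,x_M]$.

\emph{The period.} Let $\mathcal T(x)$ be the period of the orbit with $w(0)=x$. Let $w_x(\theta)$ be the corresponding solution of the limit equation, so $w_x(0)=x$ and $w_x(\pm\pi)=\Pi(x)$. With $\omega(z):=1/(1+(1+z)^2)$,
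\[
\lim_{\varepsilon\to0}\mathcal T(x)=\int_{-\pi}^{\pi}\frac{\omega\big(\kappa\,w_x(\theta)\cos\theta\big)}{(\eta^2+\sin^2\theta)\,N(\cos\theta)}\,d\theta .
\]
As $\eta\to0$, the measure $\eta\,d\theta/(\eta^2+\sin^2\theta)$ on the circle tends weakly to $\pi$ times the sum of the unit masses at $0$ and $\pi$. Also $N(-1)=N(1)$, $\omega(0)=\frac12$ and $\omega'(0)=-\frac12$. Therefore
\[
\lim_{\eta\to0}\lim_{\varepsilon\to0}\frac{\eta N(1)}\pi\,\mathcal T(x)=\omega(\kappa x)+\omega(-\kappa\Pi(x))=1+\frac\kappa2\big(\Pi(x)-x\big)+O(\kappa^2).
\]
Choose $\kappa$, then $\eta$, then $\varepsilon$ small. Then $\mathcal T-\pi/(\eta N(1))$ alternates at $x_0,\dots,x_M$.

For $1\le i\le M-1$, this function has in $(x_{i-1},x_{i+1})$ a positive maximum or a negative minimum, according to its sign at $x_i$. Consecutive extrema have opposite signs, and the others lie in disjoint intervals, so the $M-1$ points are distinct. They are isolated critical points, because $\mathcal T$ is analytic and not constant.
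\end{proof}

\end{document}
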